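\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newcommand{\bbE}{\mathbb E}\newcommand{\bbP}{\mathbb P}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}\newcommand{\bbR}{\mathbb R}\newcommand{\bbC}{\mathbb C}
\newcommand{\dd}{\mathrm d}\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{\mathbf G}\newcommand{\bM}{\mathbf M}\newcommand{\bD}{\mathbf D}
\newcommand{\bZ}{\mathbf Z}\newcommand{\bS}{\mathbf S}\newcommand{\bK}{\mathbf K}
\newcommand{\bW}{\mathbf W}\newcommand{\bfm}{\mathbf m}\newcommand{\sS}{\mathsf S}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}\newcommand{\fp}{\mathfrak p}\newcommand{\HS}{\mathrm{HS}}
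\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Universal conductance fluctuations]{Universal conductance fluctuations for a lattice Schr\"odinger operator with weak random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Landauer conductance $g$ of the two-dimensional Anderson model with weak Gaussian disorder $\lambda$. The sample has diameter $\lambda^{-2-\kappa}$, much larger than the mean free path. We prove that $g$ obeys Ohm's law with the Drude conductivity, of order $\lambda^{-2}$, and that $g-\bbE g$ converges without normalization to a Gaussian variable. The limiting variance is independent of the disorder, the energy and the size of the sample, as predicted by Altshuler and by Lee and Stone. For strongly coupled reservoirs it is a conformal invariant of the conductor, and it tends to $2/15$ for a thin wire. The proof combines a stochastic flow for a matrix-valued resolvent with a cancellation in loops of free resolvents.
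\end{abstract}

\maketitle

\section{Introduction}
The standard model of an electron in a metal with impurities, due to Anderson \cite{And}, is the random operator
\begin{equation}\label{ham}
H=H_0+\lambda V,\qquad H_0=-\tfrac12\Delta .
\end{equation}
Here $\Delta$ is the nearest-neighbor Laplacian and the values $V(x)$ are independent standard Gaussians. For small $\lambda$ the electron travels a distance of order $\lambda^{-2}$ between collisions, and on larger scales it should move like a classical particle. One wants to derive this behavior from \eqref{ham}, and to know how far a single sample deviates from it.

For the disorder average, the linear Boltzmann equation was derived in \cite{Spo,EY,Chen1}, and the heat equation, at times $\lambda^{-2-\kappa}$, in \cite{ESY}. Black, Drogin and Hern\'andez \cite{BDH} obtained diffusion of the resolvent with high probability, also in two dimensions; see \cite{Fu} for block models. The recent preprints \cite{OA1,OA2} address the spectral type in infinite volume. As for the deviations, Chen \cite{Chen2} and Butz \cite{Butz} proved that the Wigner transform is self-averaging in the kinetic limit, and Butz proposed a central limit theorem as the next problem. Such a theorem is known for a potential that decorrelates in time \cite{KR}.

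For a static potential, interference produces fluctuations of a different nature. The conductance $g$ of a metallic sample, in units of $e^2/h$, is large. A classical resistor network would have relative fluctuations proportional to the inverse square root of its volume. Altshuler \cite{Alt} and Lee and Stone \cite{LS} predicted instead that the variance of $g$ is a number of order one, which depends on the shape of the sample and not on its size or its disorder. These \emph{universal conductance fluctuations} are a basic phenomenon of mesoscopic physics \cite{LSF,Bee}.

We prove this prediction for \eqref{ham} in two dimensions, for samples of diameter $L=\lambda^{-2-\kappa}$ with small $\kappa>0$. The mean conductance is of order $\lambda^{-2}$, while
\begin{equation}\label{intro}
g-\bbE g\ \Longrightarrow\ \mathcal N(0,\Sigma),\qquad \operatorname{Var}g\to\Sigma .
\end{equation}
When the reservoirs are then coupled strongly to a conductor $\Omega$,
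\begin{equation}\label{introLS}
\Sigma\ \longrightarrow\ 12\iint_{\Omega\times\Omega}\cG_\Omega(x,y)^2\,|\nabla f_\Omega(x)|^2|\nabla f_\Omega(y)|^2\,\dd x\,\dd y ,
\end{equation}
where $\cG_\Omega$ is the Dirichlet Green function and $f_\Omega$ is the classical electrostatic potential.

We know of no earlier proof of \eqref{intro} for the Anderson model. The closest rigorous results concern other regimes or other models. In \cite{BD,BBD,VV} the disorder is sent to zero on a strip with a fixed number of channels, which leads to a diffusion of transfer matrices related to the Dorokhov--Mello--Pereyra--Kumar equation. Here the number of channels grows faster than the mean free path. Erd\H os and Knowles \cite{EK} proved the related Altshuler--Shklovskii formulas \cite{AS} for the eigenvalue counts of random band matrices.

The proof uses several known ideas. We write $g$ as a derivative of a determinant with respect to a rotation angle, following Nazarov \cite{Naz}. We switch on the potential by Brownian motion along a characteristic, as is done for random matrices in \cite{vSW,YY}. Fourth moments of rows of the resolvent control recollisions, as in \cite{BDH}; they and the entrywise square of the resolvent are also tracked in \cite{OA1}. The fluctuation of $g$ then becomes a martingale. Its bracket is deterministic because of a quantitative form of the loop cancellation of Fermi liquid theory \cite{NM}. The last step is a rigorous evaluation of the vertex known as the Hikami box \cite{Hik}.

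The prediction extends to all samples that are small compared with the localization length. Our estimates lose powers of $\lambda^2L$, and we do not reach such sizes.

\section{Main result}
We consider \eqref{ham} on $\bbZ_L^2=(\bbZ/L\bbZ)^2$ and write $\bbT^2=\bbR^2/\bbZ^2$ for the macroscopic torus. The symbol of $H_0$ is $e(p)=2-\cos p_1-\cos p_2$, and $v=\nabla e$. Fix $E\in(0,4)\setminus\{2\}$. The density of states $\rho$ and the average $\langle\cdot\rangle$ over the Fermi curve are defined by $\langle1\rangle=1$ and
\[
\rho\,\langle\beta\rangle=\int_{[-\pi,\pi]^2}\beta(p)\,\delta(e(p)-E)\,\frac{\dd p}{(2\pi)^2}.
\]
Put $\nu=\pi\rho\lambda^2$. The collision rate is $2\nu$, and the diffusion constant is $D=\langle v_1^2\rangle/(2\nu)$.

Two reservoirs are described by nonnegative profiles $w_1,w_2\in C^\infty(\bbT^2)$, neither identically zero. Set $w=w_1+w_2$ and, for $\omega\in\bbR$,
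\[
\Gamma_j(x)=\frac{D}{2L^2}\,w_j(x/L),\qquad \Gamma=\Gamma_1+\Gamma_2,\qquad E_\omega=E+\omega\frac D{L^2}.
\]
Thus couplings and energies are measured in units of the Thouless energy $D/L^2$. There is no absorption on the set where $w$ vanishes, which may be large. The \emph{Landauer conductance} at energy $E_\omega$ is the total transmission probability between the reservoirs,
\begin{equation}\label{defg}
g(\omega)=4\Tr\,\Gamma_1G\,\Gamma_2G^*,\qquad G=(H-E_\omega-i\Gamma)^{-1}.
\end{equation}
The inverse exists whenever $E_\omega$ is not an eigenvalue of $H$, hence almost surely.

The limit is expressed through the operator $\cG_\omega=(-\Delta+w-i\omega)^{-1}$ on $\bbT^2$ and the classical potential $f=\cG_0w_1$, which takes values in $[0,1]$. Let
\[
\fb=|\nabla f|^2,\qquad \fp=|\nabla f|^2+w_1(1-f)^2+w_2f^2 .
\]
The function $\fp$ is the classical dissipation density. Integration by parts gives $\int\fp=\int w_2f>0$. Define
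\begin{equation}\label{defSigma}
\Sigma(\omega)=\iint\Big(4\re\big[\cG_\omega(x,y)^2\big]\,\fp(x)\fp(y)+8\,|\cG_\omega(x,y)|^2\,\fb(x)\fb(y)\Big)\dd x\,\dd y .
\end{equation}

\begin{thm}\label{main}
There is $\kappa_0>0$, depending only on $E$, with the following property. Let $0<\kappa<\kappa_0$, and let $L\to\infty$ with $\lambda=L^{-1/(2+\kappa)}$. Then
\begin{equation}\label{ohm}
\lambda^2g(\omega)\to\langle v_1^2\rangle\int_{\bbT^2}\fp\qquad\text{in }L^2(\bbP).
\end{equation}
The finite-dimensional distributions of $\omega\mapsto g(\omega)-\bbE g(\omega)$ converge to those of a centered stationary Gaussian process, and
\[
\operatorname{Cov}\big(g(\omega),g(\omega')\big)\to\Sigma(\omega-\omega').
\]
\end{thm}

The coefficient in \eqref{ohm} is the Drude conductivity $2\pi\rho D=\lambda^{-2}\langle v_1^2\rangle$. In contrast, $\Sigma$ contains no microscopic parameter, and $\Sigma(0)>0$. Its two terms are interpreted in \cite{AS} as fluctuations of the density of states and of the diffusion constant.

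The dependence on the profiles disappears for strong contacts. Let $\Omega\subset\bbT^2$ be a smooth domain whose complement is the union of two disjoint, nonempty, smoothly bounded closed sets $K_1,K_2$. Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For large $\gamma$, take
\[
w_j(x)=\gamma^2\chi\big(\gamma\dist(x,\Omega)\big)\,1_{K_j}(x).
\]
Let $f_\Omega$ be the continuous function that is harmonic in $\Omega$, equal to $1$ on $K_1$, and equal to $0$ on $K_2$.

\begin{thm}\label{strong}
As $\gamma\to\infty$, $\int\fp$ converges to $a=\int|\nabla f_\Omega|^2$, and $\Sigma(0)$ converges to the right side of \eqref{introLS}. This limit is a conformal invariant. If $\Omega$ is an annulus, it equals
\begin{equation}\label{LSformula}
\frac{12}{\pi^4}\sum_{n\ge1}\sum_{k\in\bbZ}\Big(n^2+\frac{4k^2}{a^2}\Big)^{-2},
\end{equation}
which tends to $2/15$ as $a\to0$.
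\end{thm}

Formula \eqref{LSformula} is the Lee--Stone variance for a spinless cylinder whose ratio of circumference to length is $a$. Since $\kappa_0$ does not depend on the profiles, one may also let $\gamma$ grow sufficiently slowly with $L$.

Section \ref{sce} constructs a deterministic approximation of the resolvent. Section \ref{flow} compares it with the random resolvent and computes the bracket of the martingale. The theorems are proved in Sections \ref{proofmain} and \ref{contacts}. The estimates on free resolvents are in the appendices and do not depend on the other sections' results.

\section{Self-consistent equation}\label{sce}
Throughout,
\[
T=\lambda^2,\qquad \Lambda=\lambda^2L=\lambda^{-\kappa},\qquad N=L^2=\lambda^{-4}\Lambda^2,\qquad \eps=\frac{D}{2\nu L^2}\asymp\Lambda^{-2}.
\]
Then $\Gamma_j=\nu\eps w_j$ and $E_\omega=E+2\nu\eps\omega$. We assume that $\lambda$ is small. Constants $c,C$ may depend on $E$, the profiles and $\omega$, while constants $C_*$ depend only on $E$. The symbol $\cL$ stands for a constant times a power of $|\log\lambda|$. All of these may change from line to line.

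For a matrix $P$, $\diag P$ is the function $x\mapsto P_{xx}$. The entrywise product is $P\circ P'$, so that $(P\circ P')\phi=\diag(P\phi P'^{\,t})$.

We identify a function on $\bbZ_L^2$ with the trigonometric polynomial on $\bbT^2$ that has the same Fourier coefficients. A lattice momentum $q\in(-\pi,\pi]^2$ corresponds to the frequency $k=Lq$. Operators are extended by zero to the other frequencies. The algebra $\cW$ has the norm $\sum_k(1+|k|)^n|\hat\phi(k)|$, and every statement about $\cW$ holds for each fixed $n\ge2$.

Let $m_E=\int(e(p)-E-i0)^{-1}\dd p/(2\pi)^2$, and put
\[
z=E+Tm_E,\qquad R=(H_0-z)^{-1}.
\]
Then $\im z=\nu$. Also $R_{xx}=m_E+O(\lambda^2)$, by Poisson summation and because the density of states is analytic near $E$. Products of $R$, $\bar R$ and slowly varying functions are evaluated by Lemma \ref{chain}, which replaces $R$ by $r=(\xi-i\nu)^{-1}$ and integrates over $\xi$. We will need
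\begin{equation}\label{res}
\frac\nu\pi\int_\bbR r^2\bar r\,\dd\xi=\frac i{2\nu},\qquad \frac\nu\pi\int_\bbR r^2\bar r^2\,\dd\xi=\frac1{2\nu^2}.
\end{equation}

\subsection{The scalar equation}
\begin{lma}\label{scalar}
There is a function $m$ with $\|m-m_E\|_\cW\le\lambda^{1/2}$ such that
\[
M=(H_0-E_\omega-i\Gamma-Tm)^{-1}\quad\text{satisfies}\quad\diag M=m.
\]
Let $M'$ correspond to $\omega'$. Then $TM\circ M'\to0$ in operator norm on $L^2$ and on $\cW$. The inverse $\cR=(1-TM\circ\overline{M'})^{-1}$ exists, and $\eps\cR\to\cG_{\omega-\omega'}$ in the same norms. On $L^2$ one can write $\cR=\eps^{-1}\cG^\lambda+O(1)$, where $\cG^\lambda\to\cG_{\omega-\omega'}$ in Hilbert--Schmidt norm.
\end{lma}
\begin{proof}
Write $M=(H_0-z-W)^{-1}$ with $W=\nu\eps(2\omega+iw)+T(m-m_E)$. On the stated ball, $\|W\|_\cW\le C\lambda^2\Lambda^{-2}$. The derivative of $\diag M$ with respect to $W$ is $M\circ M$, which has norm at most $\cL\lambda^{-4/3}$ by Lemma \ref{cancel}. Hence $m\mapsto\diag M$ is a contraction of the ball.

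Expand $M=R+RWR+\cdots$. Lemma \ref{chain} gives $TM\circ M'=TR\circ R+O(\eps)$, which tends to zero. Together with \eqref{res}, it also gives
\[
\eps^{-1}(1-TM\circ\overline{M'})=\cD+\cV,\qquad \cD=\eps^{-1}(1-TR\circ\bar R),
\]
where $\cV$ is uniformly bounded and converges strongly to $w-i(\omega-\omega')$.

The operator $\cD$ is a real Fourier multiplier. For $|q|\le\lambda^{4/3}$, Lemma \ref{loop}(c) shows that the symbol of $\eps\cD$ is
\[
1-\Big\langle\frac{2\nu}{2\nu+iv\cdot q}\Big\rangle+O(\cL\lambda^{2/3})=\Big\langle\frac{(v\cdot q)^2}{4\nu^2+(v\cdot q)^2}\Big\rangle+O(\cL\lambda^{2/3}).
\]
For larger $q$ it is $1+o(1)$, by Lemma \ref{loop}(b). Since $\langle v_iv_j\rangle=\delta_{ij}\langle v_1^2\rangle$, we obtain $\cD(k)\to|k|^2$ for fixed $k$, and
\[
1+\cD(k)\ge c\min(1+|k|^2,\Lambda^2).
\]
Thus $(1+\cD)^{-1}$ converges in norm to the compact operator $(1-\Delta)^{-1}$. Its restriction to $|k|\le\Lambda$ converges in Hilbert--Schmidt norm, and the rest has norm $O(\eps)$. It follows that $1+(\cV-1)(1+\cD)^{-1}$ converges in norm. Its limit is invertible by the Fredholm alternative, because $-\Delta+w-i(\omega-\omega')$ is injective. The remaining claims follow from
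\[
\eps\cR=(1+\cD)^{-1}\big[1+(\cV-1)(1+\cD)^{-1}\big]^{-1}.\qedhere
\]
\end{proof}

\subsection{The matrix equation}
Let $\cA=\bbC[\theta]/(\theta^3)$, and let $[\theta^2]$ denote the coefficient of $\theta^2$. Bold letters denote objects with values in the $2\times2$ matrices over $\cA$. To define norms, we represent $\cA$ by triangular $3\times3$ matrices. Transposition and conjugation leave $\theta$ fixed, and $\tr$ is the $\cA$-valued trace over the $2\times2$ indices. Write $a^\oplus$ for the block diagonal matrix with entries $a$ and $\bar a$. With the Pauli matrices $\sigma_j$, set $n(\vartheta)=\sigma_3\cos\vartheta+\sigma_1\sin\vartheta$ and
\[
\bZ=E_\omega+i\Gamma_1n(\theta)+i\Gamma_2n(0).
\]
The resolvent $G$ is symmetric, so $G^*=\bar G$ and $G-\bar G=2iG\Gamma\bar G$. Expanding to second order gives
\begin{equation}\label{gen}
[\theta^2]\log\det(H-\bZ)=\tfrac i2\Tr\Gamma_1(G-\bar G)+\Tr\Gamma_1G\Gamma_1\bar G=-\tfrac14\,g .
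\end{equation}

\begin{lma}\label{matrix}
There is a function $\bfm=m^\oplus+i\theta u\sigma_1+\theta^2m_2^\oplus$, with $u$ real, such that
\[
\bM=(H_0-\bZ-T\bfm)^{-1}\quad\text{satisfies}\quad\diag\bM=\bfm .
\]
Here $u\to\pi\rho f$ uniformly, $|m_2|\le C_*$, and $|[\theta^2]\tr\bfm|\le\cL\lambda^2$. The rows of $\bM$ have $\ell^4$ norm at most $\cL$. The operator with kernel $\bM_{xy}\bM_{yx}$ has norm at most $\cL\lambda^{-4/3}$ on $\ell^2$.
\end{lma}
\begin{proof}
Let $Z=E_\omega+i\Gamma+Tm$, and use Lemma \ref{scalar} with $\omega'=\omega$. Put $y=\cR\Gamma_1$ and $f_\lambda=y/\im Z$. Then $y/\nu\to f$ and $f_\lambda\to f$ in $\cW$. With the rotation $U=\exp(-i\theta f_\lambda\sigma_2/2)$ and an unknown function $\zeta$, define $\bfm$ by
\[
\bZ+T\bfm=U(Z+\theta^2\zeta)^\oplus U^t=\re Z+i(\im Z)\,n(\theta f_\lambda)+\theta^2\zeta^\oplus .
\]
At order zero, the required equation is that of Lemma \ref{scalar}. At order one it reads $y=\Gamma_1+T(M\circ\bar M)y$, which holds by the choice of $y$. In particular $u=(y-\Gamma_1)/T\to\pi\rho f$.

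For order two we conjugate by $U$. We have $U^tH_0U=H_0+\theta A\sigma_2+\theta^2A_2$, where $A=-\frac i2[H_0,f_\lambda]$ and $A_2=-\frac18[[H_0,f_\lambda],f_\lambda]$. These are sums of lattice shifts with coefficients of order $L^{-1}$ and $L^{-2}$ in $\cW$. Therefore $U^t\bM U=\sum_j\theta^j\bM^{(j)}$, with
\begin{equation}\label{rot}
\bM^{(0)}=M^\oplus,\quad \bM^{(1)}=-M^\oplus A\sigma_2M^\oplus,\quad \bM^{(2)}=\big(M(\zeta-A_2+A\bar MA)M\big)^\oplus .
\end{equation}
Since $U^t\bZ U=E_\omega+i\Gamma_1n(\theta(1-f_\lambda))+i\Gamma_2n(-\theta f_\lambda)$, the equation at order two is
\[
\zeta=-\tfrac i2\big(\Gamma_1(1-f_\lambda)^2+\Gamma_2f_\lambda^2\big)+T\diag\big(M(\zeta-A_2+A\bar MA)M\big).
\]
It has a unique solution, because $TM\circ M\to0$. The leading symbol of $A$ is
\begin{equation}\label{syma}
\alpha=-\frac{v\cdot\nabla f}{2L},\qquad\text{with}\qquad\langle\alpha\rangle=0,\quad\langle\alpha^2\rangle=\nu^2\eps\,\fb .
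\end{equation}
The term $A_2$ is negligible, as $L^{-2}=o(\nu\eps)$. Lemma \ref{chain} and \eqref{res} now give
\begin{equation}\label{zeta}
\frac{\zeta}{\nu\eps}\to-\frac i2(\fp-\fb)+\frac i2\fb\qquad\text{in }\cW .
\end{equation}
Since $|f_\lambda|\le2$ and $\zeta=o(\nu)$, we get $|m_2|\le C_*$. Finally, $\bW=\bZ+T\bfm-z^\oplus$ satisfies the hypotheses of Lemma \ref{cancel}. That lemma and Lemma \ref{chain} give the remaining bounds.
\end{proof}

\section{Flow estimates}\label{flow}
Let $B_x(t)$ be independent standard Brownian motions, and let $B_t$ be the corresponding multiplication operator. We realize $H$ as $H_0+B_T$ and put
\[
\bZ_t=\bZ+(T-t)\bfm,\qquad \bG=\bG_t=(H_0+B_t-\bZ_t)^{-1},\qquad \bD=\diag\bG-\bfm .
\]
Then $\bG_0=\bM$ and $\bG_{xy}^t=\bG_{yx}$. Since $\overline{\bZ_t}=\sigma_2\bZ_t\sigma_2$, the coefficients of $\tr\bG_{xx}$ are real. It\^o's formula gives
\begin{align}
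\dd\bG&=-\bG\,\dd B\,\bG+\bG\bD\bG\,\dd t,\label{ito}\\
\dd\log\det(H_0+B_t-\bZ_t)&=\sum_x\tr\bG_{xx}\,\dd B_x+\frac12\sum_x\tr(\bfm_x^2-\bD_x^2)\,\dd t .\label{itodet}
\end{align}

An event is \emph{overwhelming} if its complement has probability $O(\lambda^n)$ for every $n$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\Lambda^{C_*}Y$ on an overwhelming event, for all sites and times under consideration. Only finitely many exponents $C_*$ will occur. We choose $\kappa_0$ so that $\Lambda^{C_*}\le\lambda^{-1/100}$ for all of them. Set
\[
\eta_*=\lambda^2\Lambda^{-3},\qquad t_*=T-\eta_*,\qquad \eta_t=T-t+\eta_* .
\]
Since $\int_0^T\dd t/\eta_t\le4\log\Lambda$, Gronwall's inequality with rate $C_*/\eta_t$ costs only a factor $\Lambda^{C_*}$.

We use the matrix Freedman inequality (see \cite{Tro}) in the following form. Let $\Xi_x$ be adapted $n\times n$ matrices, and let $\mathcal E$ be the event that $\int(\|\sum_x\Xi_x\Xi_x^*\|+\|\sum_x\Xi_x^*\Xi_x\|)\,\dd t\le s_0$. Then
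\begin{equation}\label{freed}
\bbP\Big(\mathcal E,\ \sup_t\Big\|\int_0^t\sum_x\Xi_x\,\dd B_x\Big\|\ge s\Big)\le2n\,e^{-s^2/(2s_0)} .
\end{equation}
Indeed, let $\mathcal M$ be the Hermitian dilation of the integral and $s_0(t)$ the integrated variance. By It\^o's formula, $e^{-a^2s_0(t)/2}\Tr e^{a\mathcal M}$ is a supermartingale for each $a>0$.

\subsection{Local law}
\begin{lma}\label{local}
On an overwhelming event, for all $t\le T$,
\begin{equation}\label{apriori}
\|\bG\|+\max_x\|\bG e_x\|_2^2\le C_*/\eta_t .
\end{equation}
Moreover $\bG_{xy}-\bM_{xy}\prec\lambda$ and $\|\bG e_x\|_4\prec1$.
\end{lma}
\begin{proof}
Let $X=\bG-\bM$. In this proof $G^\oplus$ denotes the order zero part of $\bG_t$. Put $Y=\Gamma+(T-t)\im m$ and $\mathsf n_t=\|G\|+\max_x\|Ge_x\|_2^2$. The Ward identity $G^*YG=GYG^*=\im G$ gives
\begin{equation}\label{ward}
\|Y^{1/2}GY^{1/2}\|\le1,\qquad \|Y^{1/2}G\|^2\le\|G\|,\qquad \|Y^{1/2}Ge_x\|_2^2\le|G_{xx}| .
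\end{equation}
If $t\le t_*$ and $\max|X_{xy}|\le1$, it follows that $\mathsf n_t\le C_1/\eta_t$, with $C_1$ depending only on $E$. Let $\tau\le T$ be the first time at which $\max|X_{xy}|=\lambda^{9/10}$ or $\mathsf n_t=2C_1/\eta_t$. We work on $[0,\tau]$ and show that neither equality is reached.

The part $\mathbf N$ of $\bZ_t$ of positive order in $\theta$ satisfies $|\mathbf N|\le C_*Y$, and $\bG=\sum_{j=0}^2G^\oplus(\mathbf NG^\oplus)^j$. So \eqref{ward} implies \eqref{apriori} up to time $\tau$. Interpolating between $\ell^2$ and $\ell^\infty$, we get
\begin{equation}\label{24}
\|\bG\phi\|_4\prec\lambda^{-3/2}\|\phi\|_2\qquad\text{for all }\phi .
\end{equation}

\emph{Step 1: fourth moments.} Fix $x$, and let $F=\sum_y|X_{xy}|^4$, with the Euclidean norm on blocks. Put $\phi_y=|X_{xy}|^2X_{xy}^*$. The definition of $\tau$ gives the preliminary bounds
\[
F\prec\lambda^{-1/5},\qquad \|\phi\|_2^2\prec\lambda^{8/5},\qquad \|\bG e_x\|_4^2\prec\lambda^{-1/10}.
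\]
By \eqref{ito} and \eqref{24}, the bracket of $F$ grows at rate at most $C\|\bG e_x\|_4^2\|\bG\phi\|_4^2\prec\lambda^{-3/2}$. The martingale part of $F$ is therefore $O_\prec(\lambda^{1/4})$. The drift coming from $\bG\bD\bG$ is at most $CF^{3/4}\|\bG\bD\bG e_x\|_4\prec\lambda^{-7/4}$, so its integral is also $O_\prec(\lambda^{1/4})$. By the Schur test, the It\^o correction is at most
\[
C_*\sum_{y,y'}|X_{xy}|^2|\bG_{xy'}|^2|\bG_{y'y}|^2\le\frac{C_*}{\eta_t}F^{1/2}\|\bG e_x\|_4^2\le\frac{C_*}{\eta_t}(F+\cL).
\]
Gronwall's inequality gives $F\prec1$, and hence $\|\bG e_x\|_4\prec1$.

\emph{Step 2: entries.} The bracket of $X_{xy}$ grows at rate at most $C\|\bG e_x\|_4^2\|\bG e_y\|_4^2\prec1$, so its martingale part is $O_\prec(\lambda)$. Its drift is at most $C_*\eta_t^{-1}\max|X|$. Hence $\max|X|\prec\lambda$.

\emph{Step 3: escape to the reservoirs.} Let $S=G\circ\bar G$ and $h=(\cR1-1)/T$, with $\cR$ taken at $\omega'=\omega$. Since $\eps\cR1\to\cG_01>0$ uniformly, we have $0\le h\le C\Lambda^2\lambda^{-2}$. Put $\phi_t=1+(T-t)h$ and $\psi=S\phi_t$. Then $\psi=h$ at $t=0$. With $D_0=\diag G-m$,
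\[
\dd\psi=S(\psi-h)\,\dd t+2\re\diag\big(G(D_0\,\dd t-\dd B)G\phi_t\bar G\big).
\]
The $D_0$ term is $O_\prec(\lambda^{-3})$. The bracket of $\psi_x$ grows at rate at most $C\|Ge_x\|_4^2\|G\phi_t\bar Ge_x\|_4^2\prec\lambda^{-5}$. Gronwall's inequality in $\ell^\infty$ gives $\psi-h\prec\lambda^{-3/2}$. As $\phi_t\ge1$,
\begin{equation}\label{escape}
\|Ge_x\|_2^2\le\psi_x\le C\Lambda^2\lambda^{-2}=C\Lambda^{-1}\eta_*^{-1}.
\end{equation}

\emph{Step 4: the last time interval.} On $[t_*,\tau]$, the integrated drift of $G$ has norm at most $C\lambda^{9/10}/\eta_*$. The martingale coefficients $\Xi_x=Ge_xe_x^tG$ satisfy $\sum_x\Xi_x\Xi_x^*\le\max_x\|Ge_x\|_2^2\,GG^*$, and likewise for the adjoints. By \eqref{escape}, we may take $s_0=C\Lambda^{-1}\eta_*^{-2}$ and $s=\Lambda^{-1/4}\eta_*^{-1}$ in \eqref{freed}. Thus $\|G_t-G_{t_*}\|=o(1/\eta_*)$ on an overwhelming event. Together with \eqref{escape}, this gives $\mathsf n_t\le(C_1+o(1))/\eta_t$.

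By Steps 2 and 4, the process reaches time $T$ without meeting either stopping condition.
\end{proof}

\subsection{The pair kernel}
A prime will denote a second copy of all objects. It has energy parameter $\omega'$, a new variable $\theta'$, and the same Brownian motions. Consider the operators with kernels
\[
\bS_{xy}=\bG_{xy}\otimes\bG'_{xy},\qquad \bK_{xy}=\bG_{xy}\bG_{yx} .
\]
Let $\sS_0$ be the value of $\bS$ at $t=0$.

\begin{lma}\label{pair}
The solution $\sS_t=(1-t\sS_0)^{-1}\sS_0$ of $\dot\sS=\sS^2$ exists on $[0,T]$, and
\[
\|\bS-\sS_t\|+\|\bK\|\prec\lambda^{-3/2},\qquad \|\bS\|_\HS+\|\sS_t\|_\HS+\|\bK\|_\HS\prec\lambda^{-2}.
\]
\end{lma}
\begin{proof}
By \eqref{ito}, the It\^o correction in $\dd\bS$ is $\bS^2\dd t$. The other drift terms have norm at most $C\max_{x,y}\|\bG\bD\bG e_x\|_2\|\bG'e_y\|_2$, or the same with the copies exchanged. This is $O_\prec(\lambda^{-3})$, by the Schur test.

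Each scalar component of a martingale coefficient $\Xi_a$ is a finite sum of kernels $P_{xa}P'_{ay}P''_{xy}$, where $P,P',P''$ are scalar components of $\bG$ or $\bG'$. Such a kernel maps $\phi$ to the function $x\mapsto P_{xa}(P''\phi P'^{\,t})_{xa}$. By \eqref{24},
\[
\sum_a\|Pe_a\|_4^2\,\|P''\phi P'^{\,t}e_a\|_4^2\prec\lambda^{-3}\sum_a\|\phi P'^{\,t}e_a\|_2^2\prec\lambda^{-5}\|\phi\|_2^2 .
\]
The adjoints have the same form. So \eqref{freed} bounds the martingale part of $\bS$ by $O_\prec(\lambda^{-3/2})$.

We have $\|\bS\|\le C_*/\eta_t$ by \eqref{apriori}. As long as $\|\bS-\sS_t\|\le1/\eta_t$, Gronwall's inequality therefore gives $\|\bS-\sS_t\|\prec\lambda^{-3/2}$. By continuity this holds on all of $[0,T]$. In particular $\sS_t$ exists there, and $\|1+t\sS_t\|\prec1$.

Now take $\omega'=\omega$ and substitute $\theta'=\theta$. Identify $\bbC^2\otimes\bbC^2$ with the $2\times2$ matrices, and let $\iota$ send a function to its product with the identity matrix. Since $\bG_{xy}^t=\bG_{yx}$, we have $\bK=\bS\iota$. Also $\sS_t\iota=(1+t\sS_t)\sS_0\iota$, and $\|\sS_0\iota\|\le\cL\lambda^{-4/3}$ by Lemma \ref{matrix}. This bounds $\|\bK\|$. The Hilbert--Schmidt bounds follow from $\|\bG e_x\|_4\prec1$ and $\sS_t=(1+t\sS_t)\sS_0$.
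\end{proof}

The bound on $\bK$ is smaller by $\lambda^{1/2}$ than the natural size $\lambda^{-2}$ of $\bS$. This gain makes the bracket deterministic.

\subsection{The bracket}
Let $T'=T-\lambda^{10}$. On $[0,T']$ we have the deterministic bound $\|\bG\|\le C\lambda^{-10}$, so the preceding estimates may be used inside expectations. Put
\[
\mathcal P_t=\sum_x\tr\bD_x^2,\qquad \mathcal Q_t=\sum_x\tr\bD_x\,\tr\bD'_x,\qquad \cS=T\sS_0 .
\]

\begin{lma}\label{bracket}
For $t\le T'$, all coefficients of $\mathcal P_t$ and $\mathcal Q_t$ have standard deviation $O_\prec(\lambda^{-3/2})$. Furthermore, the coefficients of $\theta^2\theta'^2$ satisfy
\begin{equation}\label{det}
\int_0^{T'}\bbE\mathcal Q_t\,\dd t=-2\log\det(1-\cS)-2\Tr\cS-\tfrac12\Tr\cS^2+O_\prec(\lambda^{1/2}).
\end{equation}
\end{lma}
\begin{proof}
We have $\partial\bD_x/\partial B_y=-\bK_{xy}$ and $\|\bD\|_2\prec\lambda\sqrt N\prec\lambda^{-1}$. The gradients of $\mathcal P_t$ and $\mathcal Q_t$ thus have $\ell^2$ norm $O_\prec(\lambda^{-5/2})$. The first claim follows from the Gaussian Poincar\'e inequality, since each $B_y(t)$ has variance at most $\lambda^2$.

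Let $k_{xy}=\tr\bK_{xy}$, so that $\Tr\bS^2=\sum_{x,y}k_{xy}k'_{xy}$. By \eqref{ito},
\[
\dd\tr\bD_x=-\sum_yk_{xy}\,\dd B_y+\sum_y\tr(\bD_y\bK_{yx})\,\dd t .
\]
The drift has $\ell^2$ norm $O_\prec(\lambda^{-5/2})$. Hence
\begin{equation}\label{first}
\frac{\dd}{\dd t}\bbE\mathcal Q_t=\bbE\Tr\bS^2+O_\prec(\lambda^{-7/2}).
\end{equation}
Using the symmetry of $\bG$ once more,
\[
\dd k_{xy}=-2\sum_a\tr(\bG_{xy}\bG_{ya}\bG_{ax})\,\dd B_a+\Big(\sum_a\tr(\bK_{ax}\bK_{ay})+2\tr\big((\bG\bD\bG)_{xy}\bG_{yx}\big)\Big)\dd t .
\]
The cross variation of $k$ and $k'$, summed over $x,y$, is $4\Tr\bS^3\,\dd t$. The drift of $k$ has Hilbert--Schmidt norm at most
\[
C\|\bK\|\,\|\bK\|_\HS+C\sqrt N\max_{x,y}\|\bG\bD\bG e_x\|_4\|\bG e_y\|_4\prec\lambda^{-7/2}.
\]
Lemma \ref{pair} also gives $\Tr\bS^3-\Tr\sS_t^3\prec\lambda^{-11/2}$. Therefore
\begin{equation}\label{second}
\frac{\dd}{\dd t}\bbE\Tr\bS^2=4\Tr\sS_t^3+O_\prec(\lambda^{-11/2}).
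\end{equation}
We have $\mathcal Q_0=0$, and the third derivative of $-\log\det(1-t\sS_0)$ is $2\Tr\sS_t^3$. Integrating \eqref{first} and \eqref{second} gives \eqref{det}. Replacing $T'$ by $T$ in the deterministic terms causes a smaller error.
\end{proof}

\section{Proof of the main theorem}\label{proofmain}
We begin with \eqref{ohm}. At time $T$, the upper right entry of the order one part of $\bG$ is $iG\Gamma_1\bar G$. Lemma \ref{local} thus gives $(G\Gamma_1\bar G)_{xx}=u(x)+O_\prec(\lambda)$. Also $0\le g\le4N$, by \eqref{ward}. Hence, in $L^2(\bbP)$,
\[
\lambda^2g=4\lambda^2\sum_x\Gamma_2(x)\,(G\Gamma_1\bar G)_{xx}\to\langle v_1^2\rangle\int w_2f=\langle v_1^2\rangle\int\fp .
\]

For the fluctuations, put $\Phi_t=-4[\theta^2]\log\det(H_0+B_t-\bZ_t)$. Then $\Phi_T=g$ by \eqref{gen}. By \eqref{itodet} and Lemma \ref{local}, $\Phi_T-\Phi_{T'}\prec\lambda^3$. Both variables are bounded by a power of $\lambda^{-1}$, so their difference tends to zero in $L^2(\bbP)$.

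Consider \eqref{itodet} on $[0,T']$. The integrated drift has standard deviation $O_\prec(\lambda^{1/2})$, by Lemma \ref{bracket}. The part of the stochastic integral that contains $[\theta^2]\tr\bfm$ has variance at most $\cL TN\lambda^4\to0$, by Lemma \ref{matrix}. Consequently
\[
g(\omega)-\bbE g(\omega)=-4\int_0^{T'}\sum_x[\theta^2]\tr\bD_x\,\dd B_x+o_{L^2}(1).
\]
The cross bracket of these real martingales for $\omega$ and $\omega'$ is $16[\theta^2\theta'^2]\int_0^{T'}\mathcal Q_t\,\dd t$. Its variance tends to zero by Lemma \ref{bracket}. In view of the central limit theorem for continuous martingales and \eqref{det}, Theorem \ref{main} follows from the next lemma.

\begin{lma}\label{hikami}
The coefficients of $\theta^2\theta'^2$ in $\Tr\cS$ and $\Tr\cS^2$ tend to zero, and
\[
-32\,[\theta^2\theta'^2]\log\det(1-\cS)\to\Sigma(\omega-\omega').
\]
\end{lma}
\begin{proof}
Conjugation by $U\otimes U'$ changes neither the traces nor the determinant. So we may assume that
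\[
\cS=\sum_{j,k\le2}\theta^j\theta'^k\cS_{jk},\qquad (\cS_{jk})_{xy}=T\,\bM^{(j)}_{xy}\otimes\bM'^{(k)}_{xy}.
\]
We call $j+k$ the order of $\cS_{jk}$. By \eqref{rot}, \eqref{zeta} and Lemma \ref{chain}, the rows and columns of $\bM^{(j)}$ have $\ell^2$ norm at most $C\lambda^{-1}\Lambda^{-j}$ and $\ell^4$ norm at most $\cL\Lambda^{-j}$. Hence
\begin{equation}\label{Sjk}
\|\cS_{jk}\|\le C\Lambda^{-j-k},\qquad \|\cS_{jk}\|_\HS\le\cL\Lambda^{1-j-k}.
\end{equation}
Thus the relevant coefficient of $\Tr\cS^2$ is $O(\cL\Lambda^{-2})$. That of $\Tr\cS$ is $\Tr\cS_{22}=O(\cL TN\lambda^4)$, by Lemma \ref{matrix}.

Call the span of $e_1\otimes e_2$ and $e_2\otimes e_1$ the \emph{diffusive sector}. Operators $\cS_{jk}$ of even order preserve this sector and its complement, while those of odd order exchange the two. By Lemma \ref{scalar},
\[
\mathbf R=(1-\cS_{00})^{-1}=\eps^{-1}\boldsymbol\cG^\lambda+\mathbf B .
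\]
Here $\mathbf B$ is bounded and preserves the sectors. The operator $\boldsymbol\cG^\lambda$ is supported in the diffusive sector and converges in Hilbert--Schmidt norm to $\boldsymbol\cG=\cG_{\omega-\omega'}\oplus\cG_{\omega'-\omega}$.

The coefficient of $\theta^2\theta'^2$ in $-\log\det(1-\cS)$ is the sum of the terms
\[
\frac1n\Tr\prod_{i=1}^n\mathbf R\,\cS_{j_ik_i},\qquad j_i+k_i\ge1,\qquad \sum j_i=\sum k_i=2 .
\]
For $n=1$, write $\Tr\mathbf R\cS_{22}=\Tr\cS_{22}+\Tr\mathbf R\cS_{00}\cS_{22}$ and discard $\Tr\cS_{22}$. Every remaining trace has at least two factors $\cS_{jk}$. Insert the decomposition of $\mathbf R$. By \eqref{Sjk}, terms without a factor $\boldsymbol\cG^\lambda$ are $O(\cL\Lambda^{-2})$, and terms with one such factor are $O(\cL\Lambda^{-1})$. Between two consecutive factors $\boldsymbol\cG^\lambda$, the total order must be even and positive. So the only other terms have exactly two of them, separated by two stretches of order two.

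We compute the strong limits of these stretches with Lemma \ref{chain}. By \eqref{rot}, the leading frozen symbols of $\bM^{(0)}$, $\bM^{(1)}$, $\bM^{(2)}$ are
\[
r^\oplus,\qquad -\alpha\,r\bar r\,\sigma_2,\qquad \big(r^2(\zeta+\alpha^2\bar r)\big)^\oplus .
\]
In the second tensor factor the momentum is reversed, so $\alpha$ changes sign. Since $\langle\alpha\rangle=0$, both $\eps^{-1/2}\cS_{10}$ and $\eps^{-1/2}\cS_{01}$ tend strongly to zero. On the diffusive sector, \eqref{res}, \eqref{syma} and \eqref{zeta} give
\begin{align*}
\eps^{-1}\cS_{20},\ \eps^{-1}\cS_{02}&\ \to\ \lim\frac1\eps\Big(\frac{i\zeta}{2\nu}+\frac{\langle\alpha^2\rangle}{2\nu^2}\Big)=\frac{\fp-2\fb}4+\frac\fb2=\frac\fp4,\\
\eps^{-1}\cS_{11}&\ \to\ -\frac{\langle\alpha^2\rangle}{2\nu^2\eps}\,\sigma_2\otimes\sigma_2=-\frac\fb2\,\sigma_2\otimes\sigma_2 .
\end{align*}
The product of a bounded, strongly convergent sequence with a Hilbert--Schmidt convergent sequence converges in Hilbert--Schmidt norm. Therefore the stretches made of two first order factors do not contribute, and
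\[
-2[\theta^2\theta'^2]\log\det(1-\cS)\to[\theta^2\theta'^2]\Tr\Big(\boldsymbol\cG\Big[\frac{\theta^2+\theta'^2}4\,\fp-\frac{\theta\theta'}2\,\fb\,\sigma_2\otimes\sigma_2\Big]\Big)^2 .
\]
The matrix $\sigma_2\otimes\sigma_2$ exchanges the two basis vectors of the diffusive sector. Hence the right side equals
\[
\tfrac14\re\Tr(\cG_{\omega-\omega'}\fp)^2+\tfrac12\Tr\big(\cG_{\omega-\omega'}\fb\,\cG_{\omega'-\omega}\fb\big).
\]
The kernel of $\cG_\omega$ is symmetric, and $\cG_{-\omega}=\overline{\cG_\omega}$. So this is $\Sigma(\omega-\omega')/16$.
\end{proof}

\section{Strong contacts}\label{contacts}
We prove Theorem \ref{strong}. Let $\delta=\max_{K_2}f$. At the points of $K_2$ at distance at least $1/\gamma$ from $\Omega$, we have $\Delta f=\gamma^2f$. The mean value formula for this equation, on discs of radius $1/\gamma$, gives $f\le\frac45\delta$ at depth at least $2/\gamma$.

Let $\Omega'$ be $\Omega$ together with the layer of $K_2$ of depth $2/\gamma$. Let $h$ be harmonic in $\Omega'$, with boundary values $1$ on $\partial K_1$ and $0$ on the other boundary. Since $f$ is subharmonic in $\Omega'$, we have $f\le\frac45\delta+h$ there. The boundaries are uniformly smooth, so $h\le C/\gamma$ in the layer. It follows that $\delta\le C/\gamma$. The same argument applies to $1-f$ on $K_1$, and the maximum principle gives
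\[
|f-f_\Omega|\le C/\gamma,\qquad |\Delta f|\le C\gamma .
\]
Since $f_\Omega$ is Lipschitz, gradient estimates on discs of radius $1/\gamma$ show that $\fb$ and $\fp$ are uniformly bounded. Iterating the mean value bound shows that $f-f_\Omega$ decays exponentially in $\gamma\dist(x,\Omega)$ inside the reservoirs. Hence $\fb$ and $\fp$ both converge to $|\nabla f_\Omega|^2$ almost everywhere.

The potentials $w$ increase with $\gamma$. So the positive, square integrable kernels $\cG_0$ decrease, and they tend to $\cG_\Omega$ on $\Omega\times\Omega$. Dominated convergence in \eqref{defSigma} gives \eqref{introLS}, as well as $\int\fp\to a$.

Both $\cG_\Omega$ and the measure $|\nabla f_\Omega|^2\dd x$ are conformally invariant. An annulus is conformal to the cylinder $(0,1)\times\bbR/a\bbZ$, on which $f_\Omega=x_1$. There \eqref{introLS} equals $12\Tr\cG_\Omega^2$, and the Dirichlet eigenvalues are $\pi^2n^2+4\pi^2k^2/a^2$. This gives \eqref{LSformula}. As $a\to0$ only $k=0$ contributes, and $12\pi^{-4}\sum_{n\ge1}n^{-4}=2/15$. \qed

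\appendix
\section{Basic estimates}
Let $n\ge1$ and $s_0,\dots,s_n\in\{\pm1\}$. Let $Q_0,\dots,Q_n\in(2\pi/L)\bbZ^2$, and let $\beta(p)=e^{ip\cdot y}$ with $y\in\bbZ^2$, $|y|\le4$. Consider the loop
\[
J=\frac1N\sum_p\beta(p)\prod_{j=0}^n\frac1{e(p+Q_j)-\re z-is_j\nu}.
\]

\begin{lma}\label{loop}
Let $Q=\max_j|Q_j|$ and $K=1+\lambda^{-2}Q$. Then
\begin{enumerate}
\item[(a)] $|J|\le C^n\lambda^{-2n}$;
\item[(b)] $|J|\le C^n\cL\lambda^{2-2n}\big(\lambda^{-1}+\dist(Q_i-Q_j,2\pi\bbZ^2)^{-1}\big)$ for $i\ne j$;
\item[(c)] $\displaystyle J=\rho\Big\langle\beta\int_\bbR\prod_{j=0}^n\frac{1}{\xi+v\cdot Q_j-is_j\nu}\,\dd\xi\Big\rangle+O\big(C^n\cL\lambda^{2-2n}K^2\big)$.
\end{enumerate}
\end{lma}
\begin{proof}
For (a) and (b), bound all but two factors by $\nu^{-1}$ and use Lemma \ref{two}. If $Q\ge c$, both terms in (c) are $O(C^n\lambda^{-2n})$, which is within the stated error. So let $Q$ be small.

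The summand is analytic for $|\im p|\le c\lambda^2$. By Poisson summation, replacing the sum by an integral costs $(C\lambda^{-2})^{n+1}e^{-c\Lambda}$. Near the Fermi curve, use as coordinates $\xi=e(p)-\re z$ and a point of the curve. With $v$ evaluated at that point,
\[
e(p+Q_j)-\re z=\xi+v\cdot Q_j+O\big(Q(Q+|\xi|+\lambda^2)\big).
\]
The Jacobian and $\beta$ equal their values on the curve up to $O(|\xi|+\lambda^2)$.

For $|\xi|\le CK\lambda^2$, replace the denominators one at a time. Each replacement leaves $n+2$ factors and costs at most $K^2\lambda^4(C\lambda^{-2})^{n+1}$, by Cauchy--Schwarz. Replacing the Jacobian and $\beta$ costs $K\lambda^2(C\lambda^{-2})^n$. For $CK\lambda^2\le|\xi|\le c$, every denominator has modulus at least $|\xi|/2$, and the error in the integrand is at most $C^n|\xi|^{-n}$. The region $|\xi|\ge c$ contributes $O(C^n)$. Adding these errors gives (c).
\end{proof}

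A \emph{chain} is an operator $P=R_0W_1R_1\cdots W_nR_n$. Each $R_i$ is $R$ or $\bar R$, and each $W_i$ is $\lambda^2b_i$ times a lattice shift, with $b_i\in\cW$. The shifts have total length at most four. The \emph{frozen symbol} of $P$ is obtained by replacing $R$ and $\bar R$ by $r$ and $\bar r$, each shift by its symbol at a point $p$ of the Fermi curve, and each $b_i$ by its value at $x$. Put $[P]=C^{n+1}\prod\|b_i\|_\cW$.

\begin{lma}\label{chain}
The rows and columns of a chain $P$ have $\ell^2$ norm at most $\lambda^{-1}[P]$ and $\ell^4$ norm at most $\cL[P]$. If $n\ge1$, then $\|\diag P\|_\cW\le[P]$. For two chains, $TP\circ P'$ has norm at most $[P][P']$ on $L^2$ and on $\cW$.

Suppose that the coefficients converge in $\cW$, and let $\Pi,\Pi'$ be the limiting frozen symbols. Then $\diag P\to\rho\langle\int\Pi\,\dd\xi\rangle$ in $\cW$ if $n\ge1$. Moreover $TP\circ P'$ converges strongly, in both spaces, to multiplication by
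\[
\frac\nu\pi\Big\langle\int_\bbR\Pi(\xi,p)\,\Pi'(\xi,-p)\,\dd\xi\Big\rangle .
\]
\end{lma}
\begin{proof}
Expand each $b_i$ in its Fourier series. A chain whose coefficients are exponentials is a modulation times a Fourier multiplier, with symbol bounded by $C^n|e(p+Q)-z|^{-1}$ for some $Q$. The row and column bounds follow from Plancherel's identity and Lemma \ref{two}. With the Schur test they give the $L^2$ bound on $TP\circ P'$.

The diagonal of such a chain is an exponential times $\lambda^{2n}J$, up to a phase of size $O(Q)$ that comes from the shifts. Lemma \ref{loop}(a) gives the bound in $\cW$. For fixed frequencies we have $Q_j=O(1/L)=o(\nu)$. So Lemma \ref{loop}(c) and dominated convergence give the limit, which is independent of $\lambda$ by scaling $\xi$. Finally, $T(P\circ P')\phi=\diag(P\lambda^2\phi P'^{\,t})$ is again the diagonal of a chain, and transposition reverses the shifts.
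\end{proof}

The last lemma of this appendix expresses the fact that a slowly varying \emph{scalar} potential hardly changes the diagonal of the resolvent.

\begin{lma}\label{cancel}
Let $\|\bW\|_\cW\le C\lambda^2$, and suppose that the order zero part of $\bW$ has norm at most $C\lambda^2\Lambda^{-2}$. Put $\bM=(H_0-z^\oplus-\bW)^{-1}$. Then the kernel $\bM_{xy}\bM_{yx}$ defines an operator of norm at most $\cL\lambda^{-4/3}$ on $\ell^2$ and on $\cW$. Moreover $\tr\bM_{xx}$ differs from its value at $\bW=0$ by $O(\cL\lambda^2)$.
\end{lma}
\begin{proof}
The operator sends $\phi$ to $\diag(\bM\phi\bM)$. Take $\phi=e^{iq\cdot x}$, and expand in powers of $\bW$, in Fourier modes and in matrix indices. Fix $n$ factors of $\bW$ with momenta $q_1,\dots,q_n$, and fix their indices. The scalar $\phi$ can be inserted into any of the $n+1$ free resolvents, and this does not change the matrix indices. The term is therefore a product of $n$ Fourier coefficients of $\bW$, times $e^{i(q+\sum q_i)\cdot x}$, times a sum $J_0+\dots+J_n$ of loops with $n+2$ denominators.

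The main terms in Lemma \ref{loop}(c) cancel in this sum. Indeed, let $F_j(\xi)=(\xi+v\cdot Q_j-is_j\nu)^{-1}$, where the $Q_j$ are the partial sums of the $q_i$, and let $h=v\cdot q$. Since $hF_k(\xi+h)F_k(\xi)=F_k(\xi)-F_k(\xi+h)$,
\[
\sum_{k=0}^n\ \prod_{j\le k}F_j(\xi+h)\prod_{j\ge k}F_j(\xi)=\frac1h\Big(\prod_jF_j(\xi)-\prod_jF_j(\xi+h)\Big).
\]
The integral of the right side over $\xi$ is zero. The case $h=0$ follows by continuity. Hence
\begin{equation}\label{gain}
\Big|\sum_kJ_k\Big|\le C^{n}\cL\lambda^{-2n}\Big(1+\lambda^{-2}\big(|q|+\textstyle\sum_i|q_i|\big)\Big)^2 .
\end{equation}
If all of $q,q_1,\dots,q_n$ are at most $\lambda^{4/3}$, this is at most $C^n\cL\lambda^{-2n-4/3}$. Otherwise each $J_k$ has two adjacent denominators whose momenta differ by more than $\lambda^{4/3}$, and Lemma \ref{loop}(b) gives the same bound.

For fixed $q_i$ and indices, the operator is a modulation times a Fourier multiplier in $q$. We can therefore sum these bounds in both operator norms. The series converges because at most two factors have positive order in $\theta$, and every other factor contributes $C\Lambda^{-2}$.

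For the last claim, replace $\bW$ by $s\bW$ with $0\le s\le1$. Then
\[
\partial_s\tr\bM_{xx}=\sum_y\tr(\bW_y\bM_{yx}\bM_{xy}).
\]
The Fourier coefficients of this function are given by the same expansion, with one more factor of $\bW$. Its momentum $q_0$ satisfies $q+q_0+\dots+q_n\in2\pi\bbZ^2$. The last factor in \eqref{gain} is then at most $4\prod_{i=0}^n(1+L|q_i|)^2$, which is absorbed by the weights in $\cW$. The sum of the moduli of all Fourier coefficients is thus at most $\cL\lambda^2$. Integrate over $s$.
\end{proof}

\section{Two-resolvent integral}
The second bound below is a two-dimensional counterpart of the two-resolvent estimate in \cite{Butz}.

\begin{lma}\label{two}
Let $\varphi(p)=|e(p)-z|^{-1}$ and $I(q)=\int\varphi(p)\varphi(p+q)\,\dd p$, with integrals over $\bbR^2/2\pi\bbZ^2$. Then
\[
\int\varphi^2\le C\lambda^{-2},\qquad I(q)\le\cL\big(\lambda^{-1}+|q|^{-1}\big),\qquad \int I^2\le\cL .
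\]
The same bounds hold for normalized sums over the momenta of $\bbZ_L^2$.
\end{lma}
\begin{proof}
The function $\varphi$ changes by at most a constant factor over distances $\lambda^2\ge1/L$. So it suffices to treat integrals. The first bound follows from the coarea formula.

Up to a positive factor, the curvature of a level curve of $e$ is $(\cos p_1+\cos p_2)(1-\cos p_1\cos p_2)$. For $E'$ near $E$, the curve $\{e=E'\}$ is therefore smooth, closed and strictly convex, with nonzero curvature. It is symmetric under $p\mapsto-p$. Parametrize it by arc length as $p(s)$, and put $h(s)=e(p(s)+q)$. We claim that, for small $\delta\ge|E'-E|$,
\begin{equation}\label{sub}
\big|\{s:|h(s)-E|\le\delta\}\big|\le C\big(\delta/|q|+\sqrt\delta\big).
\end{equation}
For small $q$ we have $h-E'=q\cdot v+O(|q|^2)$ in $C^2$. The vectors $v$ and $\partial_sv$ are linearly independent. So $|h-E'|+|h'|\ge c|q|$ and $|h''|\le C|q|$, which gives the first term.

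Now let $|q|\ge c$. Suppose that $E'=E$, $h(s)=E$ and $h'(s)=0$. Then the normals at $p$ and $p+q$ are parallel, so $p+q=-p$ modulo $2\pi\bbZ^2$. At such a point $h''=2\,p'\cdot(\nabla^2e)\,p'\ne0$. By compactness, $|h-E|+|h'|+|h''|\ge c$ for all $E'$ near $E$. This gives the second term of \eqref{sub}.

By \eqref{sub}, for $\delta_1\le\delta_2$ the set where $|e(p)-E|\le\delta_1$ and $|e(p+q)-E|\le\delta_2$ has measure at most $C\delta_1(\delta_2/|q|+\sqrt{\delta_2})$. Summing over dyadic $\delta_1,\delta_2\ge\lambda^2$, and using symmetry for $\delta_1>\delta_2$, proves the bound on $I(q)$.

Finally, $\int I^2=C\sum_{x\in\bbZ^2}|\hat\varphi(x)|^4$. Stationary phase on the level curves gives $|\hat\varphi(x)|\le\cL(1+|x|)^{-1/2}$. The sum over $|x|\le\lambda^{-2}$ is thus at most $\cL$. The rest is at most $\cL\lambda^2\sum_x|\hat\varphi(x)|^2\le\cL$.
\end{proof}

\end{document}
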